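\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[The Prandtl system past a singularity]{On the continuation of the two dimensional unsteady Prandtl system past a singularity on the axis}
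\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the two dimensional unsteady Prandtl system with odd analytic data of arbitrary size, whose tangential derivative blows up on the axis at a time $T$. First, under a sign condition on the third tangential derivative, we prove that the solution exists in a fixed neighbourhood of the axis up to time $T$ and beyond it. The continuation is a classical solution, unique in an analytic class. After time $T$ its flux jumps across the axis: the layer ejects a jet, at a rate that is bounded from below. Second, for the stable blow-up of Collot, Ghoul, Ibrahim and Masmoudi, we find the two dimensional profile before, at and after the blow-up time, we compute the initial strength of the jet, and we prove their conjecture that the exponent $7/4$ in their analytic bounds is optimal.
\end{abstract}
\maketitle

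\section{Introduction}

This paper is about the unsteady Prandtl system in the half plane $y\geq0$:
\begin{equation}\label{P}
\begin{cases}
u_t+uu_x+vu_y-u_{yy}=-p^E_x,\qquad u_x+v_y=0,\\
u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u=u^E,\qquad u|_{t=0}=u_0 .
\end{cases}
\end{equation}
The outer velocity $u^E(t,x)$ is given, and $-p^E_x=u^E_t+u^Eu^E_x$.

\subsection{On singularity formation and on what follows it}

The system is locally well posed for analytic or Gevrey data \cite{SC,KV,DG}. Its linearisation at non-monotone flows can be ill posed in Sobolev spaces \cite{GVD}. Van Dommelen and Shen \cite{VDS} observed numerically that solutions become singular in finite time, and identified this event with the separation of the layer.

When $u$ is odd in $x$, the function $\xi(t,y)=-u_x(t,0,y)$ solves the closed equation
\begin{equation}\label{xi}
\xi_t-\xi_{yy}+\Big(\int_0^y\xi\Big)\xi_y=\xi^2+P(t),\qquad \xi(t,0)=0,\qquad P(t)=p^E_{xx}(t,0).
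\end{equation}
Blow-up for \eqref{xi} was proved by E and Engquist \cite{EE}, and by Kukavica, Vicol and Wang \cite{KVW} for nontrivial outer flows. Collot, Ghoul, Ibrahim and Masmoudi \cite[Theorem 1]{CGIM} showed that, for $u^E=0$ and an $L^1$-open set of data, there are $T,\mu>0$ with
\begin{equation}\label{stable}
\lim_{t\uparrow T}\ \sup_{y\geq0}\Big|(T-t)\xi(t,y)-\sin^2\Big(\frac{y\sqrt{T-t}}{2\mu}\Big)\mathbf 1_{\{y\sqrt{T-t}\leq2\pi\mu\}}\Big|=0 .
\end{equation}
They also proved that an analytic solution of \eqref{P} following this pattern exists on a set $|x|\lesssim(T-t)^{7/4}$. This set closes at time $T$. It is also much narrower than the zone $|x|\sim(T-t)^{3/2}$, where the two dimensional profile found for the inviscid system in \cite{CGM} should appear. The appearance of this profile and the optimality of $7/4$ are left open in \cite{CGIM}. A related analysis near the axis for the inviscid primitive equations is in \cite{CIQ}.

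Our main question is what happens after time $T$. A singularity on the axis is the collision of two layers moving toward each other. Banks and Zaturska \cite{BZ} found such a collision at the equator of an impulsively rotated sphere. The formal theory of Van Dommelen and Cowley \cite{VC} explains it by postulating that the tangential position of the particles stays smooth in Lagrangian variables. Van Dommelen \cite{VD} then found that his Lagrangian computation for the sphere could be pursued past the singular time. We are not aware of a theorem that continues a solution of \eqref{P}, as a classical solution, through a singularity. We prove one here. For steady layers, see \cite{DM,DGIM} on the separation point and \cite{IM} on the flow behind it.

\subsection{A first result on the continuation past the blow-up time}

We make the following assumptions, for some $r_0>0$. They involve no smallness.
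\begin{itemize}
\item[(H1)] $u^E$ is real and odd in $x$. It extends to a $C^\infty$ function on $[0,\infty)\times\{x\in\mathbb C:|x|<r_0\}$ that is holomorphic in $x$.
\item[(H2)] $u_0$ is real and odd in $x$, and $x\mapsto u_0(x,\cdot)-u^E(0,x)$ extends to a holomorphic map from $\{|x|<r_0\}$ to the Schwartz space of $[0,\infty)$. Also $u_0(x,0)=0$ and $\pa_y^2u_0(x,0)=p^E_x(0,x)$.
\end{itemize}
Insert the series $u=-\xi x+\zeta x^3+\cdots$ in \eqref{P}. Let $T$ be the maximal time of existence of $\xi$. We assume $T<\infty$, so that $\xi$ is unbounded as $t\uparrow T$. The other coefficients solve linear equations and exist on $[0,T)$. We call them the Taylor coefficients generated by $u_0$.

To state the sign condition we replace the height $y$ by a label $Y$ that is transported and diffused:
\begin{equation}\label{label}
Y_t+uY_x+vY_y=Y_{yy},\qquad Y|_{t=0}=y,\qquad Y|_{y=0}=0 .
\end{equation}
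The maximum principle bounds $\xi$ from below. So we can fix $\alpha$ such that $\xi+\alpha\geq1$ on $[0,T)$ and $\alpha-u^E_x(t,0)\geq1$ on $[0,T+1]$. At fixed $(t,Y)$, we expand $x$ as a formal series in $X=\alpha x-u$:
\begin{equation}\label{RK}
x=R(t,Y)X+K(t,Y)X^3+\cdots .
\end{equation}
Here $R=1/(\xi+\alpha)$, and $K=R^4\zeta$ at the points where $\xi_y=0$. Proposition \ref{pr:axis} shows that, for every blow-up, the coefficients of \eqref{RK} remain smooth up to time $T$. The singular labels form the nonempty compact set $\Sigma=\{Y:R(T,Y)=0\}\subset(0,\infty)$. Our condition is
\begin{equation}\label{sign}
K(T,Y)>0\qquad\text{for all }Y\in\Sigma .
\end{equation}

\begin{theoremmain}[Continuation past the singularity]\label{th:1}
Assume {\rm(H1)}, {\rm(H2)}, $T<\infty$ and \eqref{sign}. For every integer $k\geq2$ there exist $\sigma,d>0$ and a solution $(u,v)$ of \eqref{P} on
$$[0,T+\sigma]\times(-d,d)\times[0,\infty).$$
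The function $u$ is continuous and odd in $x$. For $t>0$, the pair $(u,v)$ is of class $C^k$, and of class $C^\infty$ where $x\neq0$. Moreover:
\begin{itemize}
\item[(i)] \emph{Collision.} For $|t-T|\leq\sigma$ and $0<x<d$,
$$-\inf_{y\geq0}u(t,x,y)\approx\frac{x}{(T-t)_++x^{2/3}}+(t-T)_+^{1/2}.$$
\item[(ii)] \emph{Eruption.} The flux defect $\cQ(t,x)=\int_0^\infty(u^E-u)\,dy$ is finite and odd in $x$. It is continuous at $x=0$ for $t<T$. There is $c>0$ such that
$$\liminf_{x\downarrow0}\cQ(t,x)\geq c\qquad\text{for all }t\in(T,T+\sigma].$$
\item[(iii)] \emph{Uniqueness.} At times $0<t<T$, $u$ agrees on their common domain with any solution that is real analytic in $(x,y)$ on a strip $\{|x|<d'(t),\ y>0\}$ and has the Taylor coefficients generated by $u_0$. On the whole of $[0,T+\sigma]$, it is the only solution that is analytic in $x\in(0,d)$ at fixed $Y$, in the sense of Definition \ref{def:an}.
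\end{itemize}
\end{theoremmain}

We comment on this statement.

\medskip
\noindent{\it 1. The jet.} By (i), after time $T$ some fluid reaches the axis with a speed of order $\sqrt{t-T}$. Since $u$ is continuous and vanishes on the axis, it does so at heights that tend to infinity as $x\to0$. By (ii), it carries a flux that does not tend to zero as $t\downarrow T$. The normal velocity that a layer imposes on the outer flow is $\pa_x\cQ$, so a jump of $\cQ$ acts on the outer flow as a point source.

\medskip
\noindent{\it 2. The singularity stays at infinity.} The wall shear $u_y(t,x,0)$ is of class $C^{k-1}$ through time $T$. On the other hand $u_x(t,0,y)\to-\infty$ as $y\to\infty$ for $t\geq T$. The condition $u\to u^E$ holds at each $x$, but not uniformly in $x$.

\medskip
\noindent{\it 3. The sign condition.} It is the analogue of the condition under which a shock of the Burgers equation first forms at a given point. Both signs occur, see Proposition \ref{pr:sign}. If $K<0$ at a point of $\Sigma$, the map \eqref{RK} folds away from the axis before time $T$. This suggests an earlier singularity off the axis, but we do not prove it.

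\medskip
\noindent{\it 4. Scope.} Like \cite[Theorem 2]{CGIM}, the theorem is local near the axis, and it does not exclude other singularities in $|x|\geq d$. The time $\sigma$ is small. We do not treat the non-symmetric singularity of \cite{VDS}, and we make no claim about the Navier--Stokes equations.

\subsection{A second result on the stable singularity}

For $s,B\in\mathbb R$ and $\cX>0$, let $A=A(s,\cX,B)$ be the unique positive root of
$$A^3+\big(\tfrac14B^2-s\big)A=\cX .$$
Define the profile $\Theta$ by
\begin{equation}\label{Theta}
\Theta(s,\cX,\cY)=-A(s,\cX,B)\quad\text{when}\quad\cY=\int_{-\infty}^B\frac{dB'}{3A(s,\cX,B')^2+\frac14B'^2-s},
\end{equation}
and by $\Theta=0$ for the other values of $\cY\geq0$. The denominator equals $2A^2+\cX/A>0$. For $s<0$ this is the symmetric inviscid profile of \cite{CGM}.

\begin{theoremmain}[The stable singularity]\label{th:2}
Assume {\rm(H1)}, {\rm(H2)} and \eqref{stable}. Then $\Sigma$ is a single point $Y_0$. If $y^*(t)$ is a point where $\xi(t,\cdot)$ is maximal, then
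$$\kappa:=K(T,Y_0)=\lim_{t\uparrow T}(T-t)^4\zeta(t,y^*(t)).$$
\begin{itemize}
\item[(i)] \emph{Profile.} If $\kappa>0$, the solution of Theorem \ref{th:1} satisfies
$$\lim_{\lambda\downarrow0}\ \sqrt{\frac\kappa\lambda}\;u\Big(T+\lambda s,\ \frac{\lambda^{3/2}\cX}{\sqrt\kappa},\ \frac{\mu\cY}{\sqrt\lambda}\Big)=\Theta(s,\cX,\cY),$$
uniformly in $\cY\geq0$ and locally uniformly in $(s,\cX)\in\mathbb R\times(0,\infty)$.
\item[(ii)] \emph{Strength of the jet.} If $\kappa>0$, then $q(t)=\lim_{x\downarrow0}\cQ(t,x)$ exists for $t>T$ close to $T$, and
$$\lim_{t\downarrow T}q(t)=\frac{\pi\mu}{\sqrt\kappa}.$$
\item[(iii)] \emph{Optimality of $7/4$.} If $\kappa\neq0$, then for each $i\geq1$ there is $c_i>0$ such that the Taylor coefficients generated by $u_0$ satisfy, for $t<T$ close to $T$,
$$\sup_{y\geq0}|\pa_x^{2i+1}u(t,0,y)|\geq c_i(T-t)^{-\frac72i}.$$
\end{itemize}
\end{theoremmain}

\noindent{\it 1. On the exponent.} The upper bound of \cite[Theorem 2]{CGIM} for these derivatives is $C^{2i+1}(2i+1)!\,(T-t)^{-\frac72i-\frac18}$ for $i\geq2$. By (iii), the number $\frac72$ cannot be lowered. Hence such bounds hold for no radius $(T-t)^a$ with $a<\frac74$. The proof shows that the loss with respect to the scale $(T-t)^{3/2}$ comes from the curvature of the top of the plateau.

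\medskip
\noindent{\it 2. On the assumptions.} Every solution constructed in \cite{CGIM} from a datum in $C_c^\infty(0,\infty)$ yields examples, with any value of $\kappa$:

\begin{proposition}\label{pr:sign}
Let $u^E=0$, and let $\xi$ come from a datum satisfying {\rm(H2)} and obey \eqref{stable}. For $t_0<T$ close to $T$, there is a Schwartz function $\zeta_0$ such that, for every $\lambda\in\mathbb R$, the datum $-\xi(t_0,y)x+\lambda\zeta_0(y)x^3$ satisfies {\rm(H2)} and has $\kappa=\lambda$.
\end{proposition}

\subsection{Strategy of the proof and organisation of the paper}

In Section \ref{sec:formal} we rewrite \eqref{P} in the variables $(x,Y)$, where it is local and parabolic in $Y$, and in the variables $(X,Y)$, where its coefficients are regular at the singularity. The label \eqref{label} is borrowed from Constantin's Eulerian--Lagrangian formulation of the Navier--Stokes equations \cite{Co}. It is a nonlinear relative of the auxiliary unknown of \cite{DG}.

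In Section \ref{sec:axis} we show that the series \eqref{RK} passes smoothly through time $T$. The proof starts from the one-sided bound on $\xi_{yy}$, a device used in \cite{CO} for the Proudman--Johnson equation. We then differentiate along a vector field that almost commutes with the equation.

In Section \ref{sec:2d} we truncate the series and correct it into an exact solution, which proves Theorem \ref{th:1}. We do not ask the series to converge. The correction is holomorphic in a triangle of the complex $x$ plane, whose vertex reaches the origin at time $T$ and then stays there. Condition \eqref{sign} makes the complexified flow leave the triangle through its sides, fast enough to compensate the loss of one $x$-derivative. The remaining terms cause a growth that is polynomial in $1/|X|$, and this is beaten by the order of the truncation. Complex domains that move with the flow go back to \cite{BB}, and we solve the linear problem by Garabedian's symmetrisation \cite{Ga}. Theorem \ref{th:2} and Proposition \ref{pr:sign} are proved in Section \ref{sec:stable}.

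\section{Notation}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\leq Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The positive constants $C$ and $c$ depend on $u_0$ and $u^E$, and may change from line to line. We set
$$\tau=T-t,\qquad\beta(t)=\alpha^2+P(t),\qquad\langle Y\rangle=\sqrt{1+Y^2}.$$
A function is rapidly decreasing if it is $O(\langle Y\rangle^{-m})$ for every $m$. The letter $\chi$ denotes various smooth cut-off functions. We use without further comment the maximum principle, the Schauder estimates and the local existence theory for uniformly parabolic equations and systems \cite{LSU}. Our proofs use no result of \cite{CGIM}, apart from the existence of solutions satisfying \eqref{stable}.

\section{Changes of variables and formal solution}\label{sec:formal}

\subsection{The label variable}

Let $G=Y_y$. As functions of $(t,x,Y)$, the unknowns $u$ and $G$ should solve
\begin{equation}\label{S}
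\begin{cases}
\cL u=-p^E_x,\qquad\cL G=u_xG,\qquad\text{where }\ \cL=\pa_t+u\pa_x-G^2\pa_Y^2,\\
u=G_Y=0\ \text{ at }Y=0,\qquad(u,G)|_{t=0}=(u_0,1).
\end{cases}
\end{equation}
The second equation is equivalent to the conservation law
\begin{equation}\label{mass}
\pa_t(1/G)+\pa_x(u/G)+G_{YY}=0 .
\end{equation}
We let $G^E(t,x)$ solve $G^E_t+u^EG^E_x=u^E_xG^E$ with $G^E(0,x)=1$. It is holomorphic and even near $x=0$.

\begin{lemma}\label{lem:euler}
Let $(u,G)$ be a classical solution of \eqref{S} with $G>0$. Set $y=\int_0^YdY'/G$ and $v=y_t+uy_x+G_Y$. As functions of $(t,x,y)$, $u$ and $v$ satisfy the two equations and the wall conditions of \eqref{P}.
\end{lemma}

\begin{proof}
We have $\cL y=v$ and $G\pa_Y=\pa_y$. So $\cL$ becomes $\pa_t+u\pa_x+v\pa_y-\pa_y^2$, which gives the momentum equation. By \eqref{mass}, $Gv_Y=-(u_x-Gu_Yy_x)$, which is the incompressibility condition. At $Y=0$ we have $y=0$ and $G_Y=0$, hence $v=0$.
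\end{proof}

\begin{definition}\label{def:an}
A solution of \eqref{S} on $[0,t_1]\times(0,d)\times[0,\infty)$ with $G>0$ is analytic if every $(t,x)$ has a neighbourhood $I\times\mathcal O\subset[0,t_1]\times\mathbb C$ such that $x\mapsto(u-u^E,G-G^E)$ extends holomorphically to $\mathcal O$, with values in $C(I,H^1_Y)\cap L^2(I,H^2_Y)$.
\end{definition}

\subsection{The hodograph variable}

Where $X=\alpha x-u$ satisfies $X_x\neq0$, we regard $x$ as a function of $(t,X,Y)$ and set
$$\gamma=G/x_X,\qquad V=V^i\pa_i=x_X\pa_Y-x_Y\pa_X,\qquad\Pi=\alpha^2x-\alpha X+p^E_x(t,x).$$
The indices $i,j$ run over $\{X,Y\}$ and are summed.

\begin{lemma}\label{lem:hodo}
Where $x_X$ and $\gamma$ do not vanish, the two equations of \eqref{S} are equivalent to
\begin{equation}\label{H}
\begin{aligned}
x_t+\Pi x_X&=\gamma^2V^iV^j\pa_{ij}x+\alpha x-X,\\
\gamma_t+\Pi\gamma_X-\gamma\pa_X\Pi&=\gamma^2\big[V^iV^j\pa_{ij}\gamma+2(VV^i)\pa_i\gamma+2\gamma(x_{XY}^2-x_{XX}x_{YY})\big].
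\end{aligned}
\end{equation}
The wall conditions become $x=X/\alpha$ and $V(\gamma x_X)=0$.
\end{lemma}

\begin{proof}
The vector field $G\pa_Y$, taken at fixed $x$, equals $\gamma V$. Since $\cL Y=0$, in the new variables $\cL=\pa_t+(\cL X)\pa_X-\gamma^2V^iV^j\pa_{ij}$. The equation $\cL u=-p^E_x$ means that $\cL X=\Pi$. As $\cL x=u=\alpha x-X$, this is equivalent to the first line.

Equation \eqref{mass} says that the measure $dx\,dY/G=dX\,dY/\gamma$ is transported by the vector field $\cL+(\gamma V)^2$. The components of this field are $\Pi\delta^{iX}+\gamma V(\gamma V^i)$. Since $\pa_iV^i=0$, the conservation law reads
$$\pa_t(1/\gamma)+\pa_X(\Pi/\gamma)+\pa_{ij}(\gamma V^iV^j)=0 .$$
Expanding it gives the second line.
\end{proof}

\subsection{The formal solution}

We look for a solution of \eqref{S} as a formal series $u=\sum u^{(n)}x^{2n+1}$, $G=\sum G^{(n)}x^{2n}$. We have $u^{(0)}=-\xi$. In the variables $(t,y)$, the function $G^{(0)}>0$ solves
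$$G_t+\Big(\int_0^y\xi\Big)G_y-G_{yy}=-\xi G,\qquad G_y(t,0)=0,\qquad G(0,y)=1,$$
and $Y=\int_0^yG^{(0)}$. For $n\geq1$, the pair $(u^{(n)},G^{(n)})$ solves a linear system with principal part $\pa_t-(G^{(0)})^2\pa_Y^2$. It is coupled only at order zero, and has Dirichlet and Neumann conditions.

By (H2), the compatibility conditions for the parabolic H\"older class $C^{2+1/2}$ hold. So the coefficients exist and are unique on $[0,T)$, belong to this class, and are smooth for $t>0$. Their differences with the coefficients of $(u^E,G^E)$ are rapidly decreasing, together with their derivatives. Through Lemma \ref{lem:euler}, they correspond to the Taylor coefficients generated by $u_0$.

By Lemma \ref{lem:hodo}, we obtain for $t<T$ a formal solution of \eqref{H}:
\begin{equation}\label{series}
x=\sum_{n\geq0}R_n(t,Y)X^{2n+1},\qquad\gamma=\sum_{n\geq0}\gamma_n(t,Y)X^{2n},\qquad R_0=R,\quad R_1=K .
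\end{equation}
The outer flow has coefficients $R_n^E(t)$ and $\gamma_n^E(t)$, defined on $[0,T+1]$. For $n=0$, writing $\gamma$ for $\gamma_0$, system \eqref{H} gives
\begin{equation}\label{H0}
\begin{aligned}
R_t&=\gamma^2R^2R_{YY}-2\gamma^2RR_Y^2-1+2\alpha R-\beta R^2,\\
\gamma_t&=\gamma^2R^2\gamma_{YY}+2\gamma^2RR_Y\gamma_Y+2\gamma^3R_Y^2+(\beta R-\alpha)\gamma .
\end{aligned}
\end{equation}
For $n\geq1$ it gives a linear system
\begin{equation}\label{Hn}
\begin{aligned}
\pa_tR_n&=\gamma_0^2R^2\pa_Y^2R_n+R\,(a_1\pa_YR_n+a_2\gamma_n)+a_3R_n+F_n,\\
\pa_t\gamma_n&=\gamma_0^2R^2\pa_Y^2\gamma_n+R\,a_4\pa_Y\gamma_n+a_5\pa_YR_n+a_6R_n+a_7\gamma_n+F_n'.
\end{aligned}
\end{equation}
The $a_i$ are polynomials in $\beta$, $R$, $\gamma_0$ and their $Y$-derivatives, and $F_n,F_n'$ involve only lower coefficients. The factors $R$ in \eqref{Hn} come from $V^Y=R+O(X^2)$ and $V^X=O(X)$. For instance, $\gamma_n$ enters the first line through $V^iV^j\pa_{ij}x=XR(RR_{YY}-2R_Y^2)+O(X^3)$. No term $\pa_Y^2R_n$ occurs in the second line, because $x_{XX}$ and $\gamma_X$ are $O(X)$.

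These systems make sense when $R$ changes sign, and this suggests the following picture. Near a nondegenerate point $Y_0\in\Sigma$,
$$x\simeq X\big(T-t+b(Y-Y_0)^2+\kappa X^2\big),\qquad u\simeq-X .$$
For $t<T$ and small $x>0$, the curve $\{x=\text{const}\}$ stays close to $\{X=0\}$. For $t>T$ it makes a detour around a half ellipse of size $\sqrt{t-T}$. The fluid on this detour is the jet.

\section{Equation on the axis}\label{sec:axis}

The sign condition is not needed in this section.

\begin{proposition}\label{pr:axis}
Assume {\rm(H1)}, {\rm(H2)} and $T<\infty$. There is $\sigma_0\in(0,1]$ such that \eqref{series} extends to a formal solution of \eqref{H}, with its wall conditions, whose coefficients are $C^\infty$ on $(0,T+\sigma_0]\times[0,\infty)$. One has $\gamma_0\approx1$. The functions $R_n-R_n^E$ and $\gamma_n-\gamma_n^E$ are rapidly decreasing with all their derivatives, uniformly for $T/2\leq t\leq T+\sigma_0$. The set $\Sigma$ is a nonempty compact subset of $(0,\infty)$.
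\end{proposition}

\subsection{Bounds up to the blow-up time}

\begin{lemma}\label{lem:axis}
The functions $R$, $\gamma_0$, $1/\gamma_0$ and all their derivatives in $(t,Y)$ are bounded on $[T/2,T)\times[0,\infty)$.
\end{lemma}

\begin{proof}
We work in the variables $(t,y)$, with $t\geq T/2$. Here $\cL=\pa_t+v\pa_y-\pa_y^2$ with $v=\int_0^y\xi$, so that $[\pa_y,\cL]=\xi\pa_y$. Recall that $0<R\leq1$.

\smallskip
\noindent\textbf{Step 1} \emph{One-sided bounds.} Differentiating \eqref{xi} gives
\begin{equation}\label{xiyy}
\cL\xi_y=\xi\xi_y,\qquad\cL\xi_{yy}=\xi_y^2,\qquad\xi_{yy}(t,0)=-P .
\end{equation}
Hence $\xi_{yy}\geq-C$. When $\sup_y\xi$ is large it is attained at an interior point, and there $\xi_t\geq\xi^2-C$. Since the supremum is finite before time $T$, it follows that $\xi\lesssim1/\tau$.

The function $h=R\xi_y=\pa_y\log(\xi+\alpha)$ solves
\begin{equation}\label{h}
\cL h-2hh_y=(\alpha-\beta R)h,\qquad h_y=-P/\alpha-h^2\ \text{ at }y=0 .
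\end{equation}
The wall condition forbids a large negative minimum at $y=0$. So $h\geq-C$ by the maximum principle. In particular $\xi_y(t,0)\geq-C$, and therefore $\xi_y\geq-C(1+y)$.

\smallskip
\noindent\textbf{Step 2} \emph{The wall shear.} Fix $(t,y)$ and let $z=\xi_y(t,y)/C_1$, with $C_1$ large. If $y+z<0$, the last inequality gives $|\xi_y|\lesssim1$. Otherwise $\xi_{yy}\geq-C$ gives $\xi(t,y+z)\geq\xi(t,y)+\xi_y^2/(2C_1)$. In both cases $|\xi_y|\lesssim\tau^{-1/2}$. By \eqref{xiyy},
\begin{equation}\label{log}
|\xi_{yy}|\lesssim L:=1+|\log\tau| .
\end{equation}

Take $0\leq\chi\in C_c^\infty(0,1)$ with $\int y\chi=1$, and let $I(t)=\int\chi\xi\,dy$. The lower bound on $\xi_{yy}$ gives $\xi_y(t,0)\leq I+C$. So on $[0,1]$ we have both $|\xi|\lesssim|I|+L$ and $|\xi|\lesssim\tau^{-1/2}$. Consequently
$$|I'|=\Big|\int\chi''\xi+\chi'v\xi+\chi(2\xi^2+P)\,dy\Big|\lesssim\tau^{-1/2}(|I|+L).$$
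By Gronwall's lemma $I$ is bounded, and so is $h(t,0)$. Now \eqref{h} gives $|h|\leq C$ everywhere. Thus $\xi$ and $v$ are bounded on bounded sets of $y$. By parabolic regularity, so are all the derivatives of $\xi$.

\smallskip
\noindent\textbf{Step 3} \emph{Higher derivatives.} Let $\cZ=R^{-1}\pa_y$, so that $\cZ R=-h$. From $\cL(1/R)=(\xi-\alpha)/R+\beta$ we obtain, for any function $f$,
\begin{equation}\label{comm}
\cL\cZ f=\cZ\cL f-2h\,\pa_y\cZ f+(\beta R-\alpha+2h^2)\cZ f .
\end{equation}
Let $h_j=\cZ^jh$. These functions are bounded at $y=0$ by Step 2. From \eqref{h} and \eqref{comm},
$$\cL h_1=2Rh_1^2+\beta h^2 .$$
Here $Rh_1=h_y=R\xi_{yy}-h^2=O(L)$ by \eqref{log}, and $L$ is integrable in time. So $h_1$ is bounded.

For $j\geq2$, using $\cZ(h\pa_yf)=h\pa_y\cZ f+\cZ(hR)\cZ f$, we get by induction
$$\cL h_j+2(j-1)h\,\pa_yh_j=A_jh_j+B_j,$$
where $A_j,B_j$ are polynomials in $\beta,R,h,h_1,\dots,h_{j-1}$. So every $h_j$ is bounded.

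\smallskip
\noindent\textbf{Step 4} \emph{Conclusion.} We have $\gamma_0=\cZ Y$ and $\cL Y=0$. By \eqref{comm},
$$\cL\gamma_0+2h\pa_y\gamma_0=(\beta R-\alpha+2h^2)\gamma_0,\qquad\pa_y\gamma_0=h\gamma_0\ \text{ at }y=0 .$$
Take $\chi$ compactly supported in $[0,\infty)$ with $\chi'(0)=-1$. Comparison with multiples of $\exp(\pm(C't+C\chi(y)))$ gives $\gamma_0\approx1$. The derivatives of $\gamma_0$ near the wall are then bounded by parabolic regularity. The induction of Step 3 bounds every $\cZ^j\gamma_0$. Since $\pa_Y=\gamma_0^{-1}\cZ$, all the $Y$-derivatives of $R$ and $\gamma_0$ are bounded. The time derivatives are given by \eqref{H0}.
\end{proof}

\subsection{Continuation of the formal solution}

\begin{proof}[Proof of Proposition \ref{pr:axis}]
By Lemma \ref{lem:axis}, $R$ and $\gamma_0$ extend smoothly to $t=T$. The difference $R-R^E_0$ solves a homogeneous linear parabolic equation with bounded coefficients. Comparison with multiples of $e^{Ct}\langle Y\rangle^{-m}$ shows that it is rapidly decreasing up to time $T$, and so are its derivatives by interpolation. The same argument then applies to $\gamma_0-\gamma_0^E$. Since $\xi$ is unbounded, $R(t,0)=1/\alpha$ and $R_0^E>0$, the claim on $\Sigma$ follows.

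It remains to solve \eqref{H0} starting from time $T$, and then \eqref{Hn}, for $n=1,2,\dots$, starting from time $T/2$. The data are smooth and compatible to all orders, since they are values of smooth solutions. Choose $Y_1>0$ with $R\geq c$ on $[T/2,T]\times[0,4Y_1]$. Choose $\chi\geq0$ equal to $0$ on $[0,2Y_1]$ and to $1$ on $[3Y_1,\infty)$. In the second order terms, replace $\gamma_0^2R^2$ by
$$D^2=\gamma_0^2R^2+\nu\chi^2,\qquad0<\nu\leq1 .$$
The systems are now uniformly parabolic. They have smooth solutions as long as these remain bounded in the norms below, with $\gamma_0\geq c$, and with $R\geq c$ on $[0,4Y_1]$. We estimate, uniformly in $\nu$, for $s\geq6$ and $m\geq0$,
$$\mathsf N_s=\|\langle Y\rangle^m(R_n-R_n^E)\|_{H^{s+1}}+\|\langle Y\rangle^m(\gamma_n-\gamma_n^E)\|_{H^s}.$$

On $[0,2Y_1]$ the system is unchanged. Written for $(u^{(n)},G^{(n)})$, it is uniformly parabolic with Dirichlet and Neumann conditions. So local Schauder estimates bound all derivatives on $[0,Y_1]$ in terms of the data and of $\sup_{t'\leq t}\mathsf N_6(t')$. For $n\geq1$ this bound is affine in $\sup\mathsf N_6$.

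Away from the wall, let $f=\pa_Y^{s+1}R_n$ and $g=\pa_Y^s\gamma_n$. Differentiate \eqref{H0} or \eqref{Hn}. Every term that contains $f_Y$ or $g_Y$ carries a factor $R$ or $\pa_Y(D^2)$, and both are $O(D)$. Hence
$$|f_t-D^2f_{YY}|+|g_t-D^2g_{YY}|\leq C'D(|f_Y|+|g_Y|)+e,\qquad\|\langle Y\rangle^me\|_{L^2}\leq C'(1+\mathsf N_s).$$
The bound on $e$ follows from $H^1\subset L^\infty$, because each product has at most one factor of top order. For $n\geq1$ the constant $C'$ does not depend on the solution. For $n=0$ it depends only on the unweighted norm $\mathsf N_{\max(6,s-1)}$.

Multiply by $f$ and $g$, with the weight $\langle Y\rangle^{2m}$ and a cut-off that vanishes near the wall and equals $1$ on $[Y_1,\infty)$. The dissipation $D^2(f_Y^2+g_Y^2)$ absorbs the first order terms. The lower derivatives are estimated directly from the equations. We obtain
$$\mathsf N_s(t)^2\leq C'+C'\int^t\sup_{t''\leq t'}\mathsf N_s(t'')^2\,dt',$$
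where the first constant, in the case $n=m=0$ and $s=6$, depends only on the data.

For $n=0$, this case gives a time of existence $\sigma_0$ independent of $\nu$, on which the lower bounds for $\gamma_0$ and $R$ persist. All the other inequalities are linear, and hold on the same interval. We let $\nu\to0$ by compactness. For $n\geq1$ the limit agrees with \eqref{series} on $[T/2,T)$, where \eqref{Hn} is nondegenerate.
\end{proof}

\section{Application to the two dimensional Prandtl system}\label{sec:2d}

From now on we assume \eqref{sign}. By \eqref{H0},
\begin{equation}\label{Rt}
R_t=-1+O(|R|).
\end{equation}
Fix $\eta>0$ small and decrease $\sigma_0$, so that the set $\cU=\{(t,Y):R<\eta\}$ has compact closure in $\{t>T/2,\ Y>0\}$, and $K\geq c$ and $|R_t+1|\leq1/100$ on $\cU$. Since $R(T,\cdot)\geq0$, we have on $\cU$
\begin{equation}\label{Rlow}
R\geq0.99\,\tau\ \text{ for }t\leq T,\qquad R\geq-2(t-T)\ \text{ for }t\geq T .
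\end{equation}

We use parameters chosen in the following order: $\theta_0$ small, $m_0$ and $C_0$ large, $\e$ small, $\Lambda$, $M$ and $N$ large, and $\delta$ small. The constants $C,c$ may depend on $\theta_0,m_0,C_0$ once these are fixed, but not on the later parameters. The constants $C_*$ may depend on every parameter except $\delta$, and $o(1)$ refers to $\delta\to0$.

\subsection{The complex domain and the approximate solution}

Let $\sigma=\delta^5$. For $0\leq t\leq T+\sigma$ set
$$\theta(t)=\theta_0\Big(2-\frac t{T+1}\Big),\qquad r(t)=\delta^2(T-t)_+^{m_0},\qquad d(t)=\delta e^{-C_0t}(T+2\sigma-t)^{5/4}.$$
Then $r\leq d$ and $d\gtrsim\sigma^{29/20}$. For $x=x_1+ix_2$ let
$$\phi_1=\theta(x_1+r)-|x_2|,\qquad\phi_2=d-x_1,\qquad\phi_3=|x|,\qquad\phi=e^{-C_0t}\min(\phi_1,\phi_2,\phi_3).$$
The set $\Omega_t=\{\phi>0\}$ is a triangle with vertex $-r(t)$, with the origin removed. The function $\phi$ is comparable to the distance to $\pa\Omega_t$. Let $\bar x$ and $\bar\gamma$ be the series \eqref{series} truncated at $n=N$. (A bar over $x,\gamma,u,G$ always refers to this approximate solution.)

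\begin{lemma}\label{lem:inv}
The equation $\bar x(t,X,Y)=x$ has a solution $X(t,x,Y)=o(1)$ that is holomorphic in $x\in\Omega_t$ and positive for $x>0$. Set
$$\rho=(R^2+|X|^4)^{1/2},\qquad\ell=|X|\rho .$$
Then $|\bar x_X|\approx\rho$, $|\arg\bar x_X|\leq1/10$ and $\phi\lesssim\ell\approx|x|+|X|^3\lesssim d(t)$. If $t\leq T$ then $\ell\approx|x|$. The function $X$ extends holomorphically to the disc of centre $x$ and radius $c\ell$, and $|X|,\rho,\ell$ are comparable on this disc to their values at $x$.
\end{lemma}

\begin{proof}
Let first $0<x\leq2d(t)$. On $\cU$, for small $X>0$, the function $\bar x/X=R+(K+o(1))X^2$ is increasing, and
\begin{equation}\label{convex}
X\bar x_X-\bar x=(2K+o(1))X^3 .
\end{equation}
So there is exactly one small positive root. By \eqref{Rlow} it satisfies
\begin{equation}\label{Xup}
X\lesssim x^{1/3}+(t-T)_+^{1/2},\qquad X\leq x/R\ \text{ if }R>0 .
\end{equation}
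From \eqref{convex}, $\bar x_X\approx x/X+X^2\approx\rho$. Outside $\cU$ we have $X=x/R+O(x^3)$. This gives the stated bounds for real $x$, because $\sigma^{3/2}\lesssim d(t)$.

Since $|\bar x_{XX}|\lesssim|X|$ and $X^2\leq\rho$, the relative variation of $\bar x_X$ on the disc of centre $X$ and radius $cX$ is less than $1/100$. So $\bar x$ has a holomorphic inverse on the disc of centre $x$ and radius $c\ell$. These inverses agree on the positive axis, hence they glue. As $\ell\gtrsim x$, for $\theta_0$ small the discs of half this radius cover the sector $|x_2|\leq3\theta_0x_1$. On this sector, $X$ and $\bar x_X$ differ from their values at $x_1$ by a relative amount at most $1/100$.

For $t<T$ we have $R\gtrsim\tau$. The same argument at $X=0$ gives the inverse on $|x|\leq8r(t)$, with $X=(1+o(1))x/R$ and $\bar x_X=(1+o(1))R$. Finally, each point of $\Omega_t$ lies in the sector or satisfies $|x|\leq4r(t)$.
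\end{proof}

Let $(u^\sharp,G^\sharp)=(\alpha x-X,\bar\gamma\bar x_X)$. We modify this pair where $R\geq\eta/2$, to enforce the conditions at the wall and at infinity. There the formal solution is also a series in $x$. Let $(u^\flat,G^\flat)$ be its Taylor polynomial of degree $2N+1$, plus $\chi(Y)$ times the corresponding Taylor remainder of $(u^E,G^E)$. Here $\chi=0$ near $0$ and $\chi=1$ for large $Y$. With a cut-off $\tilde\chi(R)$ equal to $1$ for $R\leq\eta/2$ and to $0$ for $R\geq\eta$, set
$$(\bar u,\bar G)=\tilde\chi\,(u^\sharp,G^\sharp)+(1-\tilde\chi)(u^\flat,G^\flat).$$
Then $\bar u=\bar G_Y=0$ at the wall, and $\bar G=1$ at $t=0$. The differences $\bar u-u^\sharp=O(C_*|x|^{2N+3})$ and $\bar G-G^\sharp=O(C_*|x|^{2N+2})$ are supported in $\{R\geq\eta/2\}$. Define
$$\bar\cL=\pa_t+\bar u\pa_x-\bar G^2\pa_Y^2,\qquad E=(E_1,E_2)=(\bar\cL\bar u+p^E_x,\ \bar\cL\bar G-\bar u_x\bar G).$$

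\begin{lemma}\label{lem:app}
On $\Omega_t\times[0,\infty)$ we have $\re(\bar G^2)\approx\rho^2$ and, for $j\leq5$ and $l\leq2$,
\begin{equation}\label{bar}
|\pa_x^j\pa_Y^l\bar u|\lesssim|X|\ell^{-j}\rho^{-l},\qquad|\pa_x^j\pa_Y^l\bar G|\lesssim\ell^{-j}\rho^{1-l},\qquad|\pa_x^jE|\leq C_*|X|^{2N}\ell^{-j}\langle Y\rangle^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:inv} and Cauchy's estimates it suffices to treat $j=0$. At fixed $x$ we have $\pa_Y=\bar x_X^{-1}V$, with $V=\bar x_X\pa_Y-\bar x_Y\pa_X$. Since $\bar x_Y$ is divisible by $X$, the field $V$ preserves the ideal generated by $X$. It also preserves the ideal generated by $R$ and $X^2$, which contains $\bar x_X$ and whose elements are $O(\rho)$. This gives the first two bounds.

Where $R<\eta/2$, the same formulas show that $\bar x_XE$ is a smooth function of $(t,X,Y)$, holomorphic in $X$. By Lemma \ref{lem:hodo} and Proposition \ref{pr:axis}, it vanishes at $X=0$ to order $2N+2$ wherever $R\neq0$. This set is dense by \eqref{Rt}, so the vanishing holds everywhere. Thus $|E|\leq C_*|X|^{2N+2}/\rho\leq C_*|X|^{2N}$.

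Where $R\geq\eta/2$, the pair $(\bar u,\bar G)$ is holomorphic in a fixed disc and has the Taylor polynomial of the formal solution, so $E=O(C_*|x|^{2N+2})$. For large $Y$ the pair differs from the exact solution $(u^E,G^E)$ by rapidly decreasing functions, which gives the decay.
\end{proof}

A dot will denote the derivative $\pa_t+\re\bar u\,\pa_{x_1}+\im\bar u\,\pa_{x_2}$ along the complexified flow, at fixed $Y$. The next lemma is the heart of the construction.

\begin{lemma}[Outflow]\label{lem:out}
One has $\dot\phi\leq-c\ell$ almost everywhere in $\Omega_t\times[0,\infty)$.
\end{lemma}

\begin{proof}
We show that $\dot\phi_i\leq C\phi_i-c\ell$ wherever $\phi_i$ is the smallest of the three functions, with $C$ independent of $C_0$. The factor $e^{-C_0t}$ then absorbs $C\phi_i$. Recall that $\bar u=\alpha x-X+O(|x|^3)$.

\smallskip
\noindent\textbf{Step 1} \emph{The sides, when $r=0$.} By symmetry let $0<x_2\leq\theta x_1$. Then
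$$\dot\phi_1=\theta'x_1+\alpha\phi_1-\theta\re X+\im X+O(x_1^3).$$
Let $X_1=X(t,x_1,Y)>0$. We have $|X_{xx}|\lesssim X_1\rho^{-3}$, $|X_{xxx}|\lesssim\rho^{-4}$ and $x_2\lesssim\theta X_1\rho$. Taylor's formula at the real point $x_1$ gives
$$-\theta\re X+\im X=-\theta X_1+\frac{x_2}{\bar x_X}+O\Big(\frac{\theta^3X_1^3}\rho\Big)\leq-\theta\,\frac{X_1\bar x_X-x_1}{\bar x_X}+O\Big(\frac{\theta^3X_1^3}\rho\Big),$$
where $\bar x_X$ is evaluated at $X_1$. On $\cU$, by \eqref{convex} and $K\geq c$, this is at most $-c\theta X_1^3$ if $\theta_0$ is small. Outside $\cU$ it is $O(x_1^3)$. Since $\theta'=-\theta_0/(T+1)$, in both cases $\dot\phi_1\leq\alpha\phi_1-c(x_1+X_1^3)$.

\smallskip
\noindent\textbf{Step 2} \emph{The sides, when $r>0$.} We apply Step 1 at the point $x+r$. Since $|\bar u_x|\lesssim1/\rho\lesssim1/\tau$, we have $|\bar u(x+r)-\bar u(x)|\lesssim r/\tau$. Therefore
$$\dot\phi_1\leq\alpha\phi_1-c|x+r|+(C-m_0\theta)\,r/\tau .$$
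This is enough for $m_0$ large, because $\ell\approx|x|$.

\smallskip
\noindent\textbf{Step 3} \emph{The puncture.} If $\phi_3\leq\phi_1$ then $|x|\leq r$ and $\re(X/x)>0$. Hence $\dot\phi_3=|x|\re(\bar u/x)\leq C\phi_3$. This is enough because $\ell\approx\phi_3$.

\smallskip
\noindent\textbf{Step 4} \emph{The end.} If $\phi_2\leq\phi_1$ then $d/2\leq x_1\leq d$. With $\tau'=T+2\sigma-t$,
$$\dot\phi_2\leq-C_0d-\frac{5d}{4\tau'}+|X|+Cd .$$
Outside $\cU$ we have $|X|\leq Cd$. On $\cU$, if $\tau\geq100\sigma$, then \eqref{Rlow} and \eqref{Xup} give $|X|\leq1.01\,d/(0.99\,\tau)\leq1.05\,d/\tau'$. If $\tau\leq100\sigma$, then $\tau'\leq102\sigma$ and
$$|X|\lesssim d^{1/3}\lesssim\sigma^{1/30}d/\sigma=o(1)\,d/\tau' .$$
So $\dot\phi_2\leq-d$ for $C_0$ large, and $\ell\lesssim d$.
\end{proof}

\subsection{Linear bounds}

Write $(u,G)=(\bar u,\bar G)+U$ with $U=(w,g)$. System \eqref{S} becomes
\begin{equation}\label{L}
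\begin{cases}
\bar\cL w+\bar u_xw-2\bar G\bar u_{YY}g=F_1,\\
\bar\cL g-\bar Gw_x+\bar G_xw-(\bar u_x+2\bar G\bar G_{YY})g=F_2,\\
w=g_Y=0\ \text{ at }Y=0,
\end{cases}
\end{equation}
with $F=-E+NL(U)$, where
\begin{equation}\label{NL}
NL(U)=\begin{pmatrix}(2\bar Gg+g^2)w_{YY}+g^2\bar u_{YY}\\(2\bar Gg+g^2)g_{YY}+g^2\bar G_{YY}\end{pmatrix}+\begin{pmatrix}-ww_x\\gw_x-wg_x\end{pmatrix}.
\end{equation}
We first solve \eqref{L} for a given $F$. Introduce the weight
$$\cW=\langle Y\rangle^4|X|^{-2M}\omega^{2\Lambda},\qquad\omega=R+\rho .$$
For functions holomorphic in $x$, set
$$[f]^2=\sum_{j\leq4}(\e\ell)^{2j}|\pa_x^jf|^2,\qquad[U]^2=[w]^2+\e^2|X|^2[g]^2,\qquad[U]_1^2=[U]^2+\e^2\rho^4[U_Y]^2 .$$
With integrals over $\Omega_t\times[0,\infty)$, we define the energy, the gain due to the outflow, and the dissipation:
$$\cE=\int\phi\cW[U]_1^2,\qquad\cB=\int\ell\,\cW[U]_1^2,\qquad\cD=\int\phi\cW\rho^2\big([U_Y]^2+\e^2\rho^4[U_{YY}]^2\big).$$
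Let $\mathfrak X$ be the Banach space of pairs $U$ that are holomorphic in $x\in\Omega_t$, lie in $C_tH^1_Y\cap L^2_tH^2_Y$ locally in $(t,x)$, satisfy the wall conditions, and have finite norm
$$\|U\|^2=\sup_t\cE+\int_0^{T+\sigma}(\cB+\cD)\,dt .$$
For the source we set
$$\|F\|_*^2=\inf\int_0^{T+\sigma}\!\!\int\cW\big(\phi[F']^2+\phi^2\ell^{-1}[F'']_1^2\big)\,dt .$$
The infimum is over the decompositions $F=F'+F''$ into holomorphic functions such that $F_1''=0$ at the wall.

\begin{proposition}\label{pr:lin}
Let $\e$ be small, then $\Lambda$ large, both independently of $M$ and $N$. For every holomorphic datum with $\cE(0)<\infty$ and $w|_{Y=0}=0$, and every $F$ with $\|F\|_*<\infty$, problem \eqref{L} has a unique solution in $\mathfrak X$, and
$$\|U\|^2\leq C_*\big(\cE(0)+\|F\|_*^2\big).$$
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1} \emph{The weights.} We have $X_x=1/\bar x_X$, $X_Y=-\bar x_Y/\bar x_X$ and $\dot X=(\bar u-\bar x_t)/\bar x_X$. By \eqref{Rt},
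$$\bar u-\bar x_t=X(\alpha R-1-R_t)+O(|X|^3)=O(|X|\rho).$$
Hence $\ell|X_x|+\rho|X_Y|+|\dot X|\lesssim|X|$.

Next, $\omega(\rho-R)=|X|^4$, so that $\omega\geq|X|^4/(2\rho)\gtrsim|X|^4$. For any derivation $\pa$ this gives
$$\pa\log\omega=\pa R/\rho+O(|\pa\log|X||),\qquad\pa\log\rho=O(|\pa R|/\rho+|\pa\log|X||).$$
In particular $\dot\omega/\omega=-1/\rho+O(1)$ by \eqref{Rt}. Let $\cV$ be $\cW$ multiplied by any of the powers of $\ell,\rho,|X|$ that occur in $\cE$ or $\cB$. Then
\begin{equation}\label{W}
\ell|\nabla_x\cV|+\rho|\pa_Y\cV|\leq C_*\cV,\qquad\dot\cV\leq\Big(-\frac{2\Lambda-C}\rho+C_*\Big)\cV .
\end{equation}
Note that $M$ does not enter the coefficient of $1/\rho$.

If $f$ is holomorphic then $\pa_x\overline{f_x}=0$, so $\int\phi^2\ell\cV|f_x|^2=-\int\pa_x(\phi^2\ell\cV)f\overline{f_x}$. With Cauchy--Schwarz, \eqref{W} and $\phi\lesssim\ell$, this yields
\begin{equation}\label{cacc}
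\int\phi^2\ell\,\cW[U_x]_1^2\leq C\cB+C_*\cE .
\end{equation}

\smallskip
\noindent\textbf{Step 2} \emph{The energy identity.} Let $f$ be one of the functions $\pa_x^jw$, $\pa_x^jg$ with $j\leq4$, and let $\cV$ be its weight in $\cW[U]^2$. It satisfies a Dirichlet or a Neumann condition. Set
$$\mathsf Tf=\cV f-\e^2\pa_Y(\rho^4\cV f_Y).$$
We multiply $\bar\cL f$ by $2\phi\overline{\mathsf Tf}$, take the real part, integrate by parts and sum over $f$. There is no wall term.

The operator $\pa_t+\bar u\pa_x$ produces $d\cE/dt$, the terms containing $\dot\phi$ and $\dot\cV$, a divergence term of size $|\bar u_x|\lesssim1/\rho$, and the commutator
$$I=2\e^2\sum\re\int\phi\rho^4\cV\,\bar u_Yf_x\overline{f_Y}.$$
The diffusion produces at least $c\cD-C_*\cE$, by Lemma \ref{lem:app} and \eqref{W}. With Lemma \ref{lem:out} we get
\begin{equation}\label{en}
\frac{d\cE}{dt}+c\cB+c\cD+(2\Lambda-C)\int\frac{\phi\cW}\rho[U]_1^2\leq C_*\cE+|I|+2\sum\Big|\int\phi\,\bar\cL f\,\overline{\mathsf Tf}\Big| .
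\end{equation}
Since $|\bar u_Y|\lesssim\ell/\rho^2$, inequality \eqref{cacc} gives $|I|\leq C\e\cB+C_*\cE$.

\smallskip
\noindent\textbf{Step 3} \emph{The right-hand side.} A term $H$ in $\bar\cL f$ can be estimated in two ways. By Young's inequality, for any small $c'>0$,
\begin{equation}\label{t1}
\Big|\int\phi H\overline{\mathsf Tf}\Big|\leq\Big|\int\phi\cV H\overline f\Big|+C(c')\,\e^2\int\phi\cV\rho^2|H|^2+c'\cD+C_*\cE .
\end{equation}
If $f$ satisfies the Neumann condition, or if $H=0$ at the wall, an integration by parts gives
\begin{equation}\label{t2}
\Big|\int\phi H\overline{\mathsf Tf}\Big|\leq\Big(\int\phi^2\ell^{-1}\cV\big(|H|^2+\e^2\rho^4|H_Y|^2\big)\Big)^{1/2}\cB^{1/2}.
\end{equation}
We apply $\pa_x^j$ to \eqref{L} and use \eqref{bar}. There are four kinds of terms.

(a) The term $\bar G\pa_x^{j+1}w$ in the equation for $\pa_x^jg$. The weight of $g$ carries the extra factor $\e|X|$, and $\e|X||\bar G|\lesssim\e\ell$. By \eqref{t2} and \eqref{cacc}, the contribution is at most $C\e\cB+C_*\cE$.

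(b) The commutators $\pa_x^i(\bar G^2)\pa_x^{j-i}U_{YY}$ with $i\geq1$. They satisfy $\cV|H|^2\lesssim\e^2\rho^4\cW[U_{YY}]^2$, so the second term in \eqref{t1} is $O(\e^2\cD)$. In the first term we integrate by parts in $Y$. There is no wall term, and we get $C\e\cD+C_*\int\phi\cW\rho[U_Y][U]$. In total the contribution is at most $(2c'+C\e)\cD+C_*\cE$.

(c) All the other linear terms. They contain no $Y$-derivative of $U$ and at most $j$ derivatives in $x$. They satisfy $\cV|H|^2\lesssim(\e\rho)^{-2}\cW[U]^2$. The largest one comes from $\bar G\bar u_{YY}g=O(|X||g|/\rho)$. By \eqref{t1}, the contribution is at most $C\e^{-1}\int\phi\cW\rho^{-1}[U]^2+c'\cD+C_*\cE$.

(d) The source. We use \eqref{t1} for $F'$ and \eqref{t2} for $F''$.

We fix $c'$ small, then $\e$ small, then $\Lambda\geq C/\e$. The terms in $\cB$, $\cD$ and $\rho^{-1}$ are absorbed by the left side of \eqref{en}. Gronwall's lemma gives the estimate.

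\smallskip
\noindent\textbf{Step 4} \emph{Existence.} Steps 1--3 hold with $(\phi-\varsigma)_+$ in place of $\phi$, for any solution defined on $\{\phi>\varsigma/2\}$, with constants independent of $\varsigma>0$. This weight has compact support, which justifies the integrations by parts in $x$. So it suffices to construct a solution on each set $\{\phi>\varsigma\}$. The estimate shows that these solutions agree, and we let $\varsigma\to0$.

Write \eqref{L} as $U_t+\mathbb A\pa_xU-\bar G^2U_{YY}+\mathbb BU=F$. Let $\mathbb A^*$ be the adjoint of $\mathbb A$ for the Hermitian form $|w|^2+\e^2|X|^2|g|^2$, and let $\bar\pa=\frac12(\pa_{x_1}+i\pa_{x_2})$. Following \cite{Ga}, we add the term $\mathbb A^*\bar\pa U$ to the left side. The first order part in $(x_1,x_2)$ is then symmetric.

Outside a compact neighbourhood of $\{\phi\geq\varsigma\}$ we cut off the coefficients and the data, and replace $\bar G^2$ by $1$. On that neighbourhood $\rho$ and $|X|$ are bounded from below, and everything is smooth in $x$. We obtain a linear system on $\mathbb C\times[0,\infty)$ that is symmetric hyperbolic in $x$ and uniformly parabolic in $Y$. The energy method with Friedrichs mollifiers in $x$ gives a solution with all its $x$-derivatives in $C_tL^2\cap L^2_tH^1_Y$, with the weight $\langle Y\rangle^4$. Parabolic regularity at fixed $x$ improves this to $C_tH^1_Y\cap L^2_tH^2_Y$.

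On $\{\phi>\varsigma\}$ the function $\bar\pa U$ solves a homogeneous system with the same principal part, the same wall conditions and zero datum. The off-diagonal entry of $\mathbb A$ has size $O(\e\ell)$ for our Hermitian form. So in the $L^2$ estimate with weight $(\phi-\varsigma)_+$, the terms where the weight is differentiated have the sign of $\dot\phi+O(\e\ell)\leq0$. Hence $\bar\pa U=0$ there, and $U$ solves \eqref{L}.
\end{proof}

\subsection{Nonlinear bounds}

Let $m=\max(10,k+3)$ and choose $M=4\Lambda+9+m$.

\begin{lemma}\label{lem:nl}
If $\|U\|\leq1$ and $\|U'\|\leq1$, then
\begin{gather}
|\pa_x^jU|\leq C_*\|U\|\,|X|^m\ell^{-j}\langle Y\rangle^{-2}\qquad(j\leq2),\label{sup}\\
\|NL(U)-NL(U')\|_*\leq C_*(\|U\|+\|U'\|)\|U-U'\| .\label{prod}
\end{gather}
\end{lemma}

\begin{proof}
Fix $t$. To each point $(x_*,Y_*)$ we attach the box
$$\{x\in\Omega_t:|x-x_*|<c\ell\}\times\{Y\geq0:|Y-Y_*|<c\rho\},$$
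with $\ell,\rho$ evaluated at that point. By Step 1 above, $|X|$, $\rho$, $\ell$ and $\cW$ are constant on a box up to a factor $C_*$. A maximal separated family of centres therefore gives a covering by boxes with bounded overlap.

Rescale $x$ and $\phi$ by $\ell$, and $Y$ by $\rho$. The base of the box becomes a convex set: it avoids the puncture, because $\ell\approx|x|$ for $t<T$. It contains a disc of radius comparable to $1$, because $\ell\lesssim d(t)$. For $H=L^2$ or $H^1$ of the rescaled interval, let
$$|f|_H^2=\sum_{j\leq4}\int\phi\,\|\pa_x^jf\|_H^2\,dx_1dx_2 .$$
By Lemma \ref{lem:A}, $|f|_H$ controls $\sup_x\|\pa_x^jf\|_H$ for $j\leq2$.

The contribution of the box to $\cE$ is at least $C_*^{-1}\cW\ell^3\rho^3|X|^2|U|_{H^1}^2$. We have $\rho\geq|X|^2$, $\ell\geq|X|^3$ and $\omega\gtrsim|X|^4$. Hence
\begin{equation}\label{box}
|U|_{H^1}\leq C_*\cE^{1/2}|X|^{M-4\Lambda-9}\langle Y\rangle^{-2}=C_*\cE^{1/2}|X|^m\langle Y\rangle^{-2}.
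\end{equation}
This proves \eqref{sup}.

For \eqref{prod} we take the first vector in \eqref{NL} as $F'$ and the second as $F''$. Note that $ww_x=0$ at the wall. Let $f_1,f_2$ be components of $U$, $U'$ or $U-U'$. When at most four $x$-derivatives fall on a product of two factors, one factor receives at most two. Since $H^1\cdot L^2\subset L^2$, this gives on each box
$$|f_1\pa_Y^2f_2|_{L^2}\leq C_*|f_1|_{H^1}|\pa_Y^2f_2|_{L^2},\qquad|f_1f_2|_{H^1}\leq C_*|f_1|_{H^1}|f_2|_{H^1}.$$
Similarly, in $\pa_x^if_1\,\pa_x^{j+1-i}f_2$ with $i\leq j\leq4$, one factor has at most two derivatives. We put it in $L^\infty_xH^1_Y$. The other factor has at most five derivatives, and is measured by $\cB$ or by the left side of \eqref{cacc}.

In each product we bound one factor by \eqref{box} and keep the other in its weighted norm. Returning to the original variables and to the weights of $\cE,\cB,\cD$ costs at most $|X|^{-10}$: the worst loss is $\rho^{-3}$, for the terms with $\pa_Y^2$. This is compensated by $|X|^m$. Summing over the boxes and integrating in time gives \eqref{prod}.
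\end{proof}

\subsection{Proof of Theorem \ref{th:1}}

\noindent\textbf{Step 1} \emph{The fixed point.} Take $N=M$. The datum is $U(0)=(u_0-\bar u(0),0)$. It is $O(C_*|x|^{2N+3})$, rapidly decreasing with its derivatives, and zero at the wall. With \eqref{bar}, and since $\Omega_t$ has diameter $O(\delta)$, we get $\cE(0)+\|E\|_*^2\leq C_*\delta^3$.

By Proposition \ref{pr:lin} and \eqref{prod}, for $\delta$ small, the map that sends $U$ to the solution of \eqref{L} with $F=-E+NL(U)$ is a contraction on a ball of $\mathfrak X$ of radius $C_*\delta^{3/2}$. Its fixed point gives a solution $(u,G)$ of \eqref{S} on $\Omega_t\times[0,\infty)$ for $0\leq t\leq T+\sigma$. By uniqueness it is real for real $x$. Set $d=d(T+\sigma)$. For $0<x<d$, \eqref{sup} gives
\begin{equation}\label{final}
u=\alpha x-X+O(X^3),\qquad G=(\gamma_0+O(X^2))\,\bar x_X\approx\rho,
\end{equation}
and $|u-u^E|\lesssim x\langle Y\rangle^{-2}$ for large $Y$. We extend $u$ as an odd function of $x$, and $G$ as an even one.

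\smallskip
\noindent\textbf{Step 2} \emph{Regularity.} For $x\neq0$ the system is uniformly parabolic in $Y$, locally in $x$, and the $x$-derivatives are controlled by Cauchy's estimates. The bounds in $\mathfrak X$ and the equation make the solution H\"older continuous in $(t,Y)$. A Schauder bootstrap shows that it is $C^\infty$ for $t>0$.

Let $Y_-(t)\in(0,\infty]$ be the first zero of $R(t,\cdot)$. Near a point with $t>0$ and $Y<Y_-(t)$ we have $\rho\approx1$ and $\ell\approx|X|\approx|x|$. There $(\bar u,\bar G)$ is smooth across $x=0$, with the right parities. For small $x_*>0$ we run the same bootstrap on the disc $|x-x_*|<cx_*$, in the variable $x/x_*$ and for the unknowns $(w/x_*,g)$. The coefficients are smooth uniformly in $x_*$. So $\pa_x^j\pa_{t,Y}^lU=O(x^{m-1-j})$ for all $j$ and $l$. Hence $(u,G)$ is of class $C^{m-2}$ on the open set $\{x\neq0\}\cup\{x=0,\ Y<Y_-(t)\}$, for $t>0$.

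The function $y=\int_0^YdY'/G$ maps $[0,\infty)$ onto itself when $x\neq0$. When $x=0$ it maps $[0,Y_-(t))$ onto $[0,\infty)$, because $G=\gamma_0R$ is Lipschitz. So the change of variables is a diffeomorphism from this open set onto $\{|x|<d,\ y\geq0\}$. Lemma \ref{lem:euler} gives a solution of \eqref{P} of class $C^{m-3}\subset C^k$. The limit $u\to u^E$ follows from Step 1 for $x\neq0$, and both sides vanish for $x=0$.

\smallskip
\noindent\textbf{Step 3} \emph{Proof of} (i). By \eqref{final}, $-u\lesssim X$. The upper bound follows from \eqref{Rlow} and \eqref{Xup}. For $Y\in\Sigma$ we have $R=(1+o(1))(T-t)$ and $x=o(X)$. So $-u\approx X$, and solving $X(R+(K+o(1))X^2)=x$ gives the lower bound.

\smallskip
\noindent\textbf{Step 4} \emph{Proof of} (ii). We have $\cQ=\int_0^\infty(u^E-u)G^{-1}dY$. Large labels contribute $O(x)$. For $t<T$ the whole integral is $O(x/\tau^2)$.

Let $t>T$. Since $u^E-u\geq-Cx$ and $\rho\gtrsim x^{2/3}$, the negative part of the integrand contributes $O(x^{1/3})$. Fix $Y_0\in\Sigma$. As $R(T,Y)\lesssim(Y-Y_0)^2$, we have $-R\approx t-T$ for $|Y-Y_0|\leq c\sqrt{t-T}$. On this interval, for $x$ small, $X\approx\sqrt{t-T}$ and $G\approx t-T$. So the interval contributes at least $c$.

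\smallskip
\noindent\textbf{Step 5} \emph{Proof of} (iii). For $t<T$ the puncture of $\Omega_t$ is removable, by \eqref{sup}. So $(u,G)$ is holomorphic near $x=0$ at fixed $Y$. Its Taylor coefficients solve the linear systems of Section \ref{sec:formal}. Those of the wrong parity solve homogeneous systems with zero data. Hence its Taylor series is the formal solution. If $u'$ is a solution as in (iii), the function
$$x\mapsto u'(t,x,y(t,x,Y))-u(t,x,Y)$$
is real analytic on an interval around $0$, and its Taylor series at $0$ vanishes. So it vanishes on the whole common interval.

Now consider two analytic solutions of \eqref{S} that agree up to a time $t_0$, and fix $x_*\in(0,d)$. Near $(t_0,x_*)$ their difference $U$ solves a linear system
$$U_t+\mathbb AU_x-G^2U_{YY}+\mathbb BU=0 .$$
Here $\mathbb A$ is bounded and holomorphic, $\re G^2\geq c$, $G_Y\in L^\infty_tL^2_Y$, and $\mathbb B\in L^\infty+L^2_tL^2_Y$, uniformly in $x$. We perform the $L^2$ estimate with the weight $\psi=(r_1-C'(t-t_0)-|x-x_*|)_+$, where $r_1$ is small. By holomorphy,
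$$\int\psi\langle\mathbb AU_x,U\rangle=-\int\langle\pa_x(\psi\mathbb A)U,U\rangle,$$
and this is absorbed by the term coming from $\psi_t$ if $C'$ is large. The terms with $G_Y$ and $\mathbb B$ are handled by $\|U\|_{L^\infty_Y}^2\lesssim\|U\|_{L^2_Y}\|U\|_{H^1_Y}$ and Gronwall's lemma. So $U=0$ near $x_*$ for a short time, and then on all of $(0,d)$ by analyticity. The two solutions therefore agree at all times. \qed

\section{The stable singularity}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{th:2}]
\noindent\textbf{Step 1} \emph{Nondegeneracy.} Let $Y_0\in\Sigma$, $b=\frac12R_{YY}(T,Y_0)\geq0$ and $\gamma_*=\gamma_0(T,Y_0)$. By \eqref{Rt}, locally uniformly in $Z$,
$$R(t,Y_0+\sqrt\tau Z)=\tau\,(1+bZ^2+o(1))\qquad\text{as }t\uparrow T .$$
On the axis $dy=dY/(\gamma_0R)$. If $b=0$, the set $\{\tau\xi\geq1/2\}$ would have length much larger than $\tau^{-1/2}$, contradicting \eqref{stable}. So each point of $\Sigma$ is isolated.

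If $\Sigma$ had two points, $\xi$ would stay bounded at a label lying between two labels where $\tau\xi\to1$. This also contradicts \eqref{stable}. So $\Sigma=\{Y_0\}$, and $R\approx\tau+(Y-Y_0)^2$ for bounded $Y$ and $t\leq T$.

The height of the label $Y_0$ is $(1+o(1))\pi/(2\gamma_*\sqrt{b\tau})$. Comparison with \eqref{stable} gives
$$\mu=\frac1{2\gamma_*\sqrt b}.$$
At $y^*(t)$ we have $\xi_y=0$, so $\zeta=K/R^4$. Moreover the label of $y^*(t)$ tends to $Y_0$, and $R/\tau\to1$ there. This gives the formula for $\kappa$.

\smallskip
\noindent\textbf{Step 2} \emph{The profile.} Let $(s,\cX)$ stay in a compact subset of $\mathbb R\times(0,\infty)$. Put
$$t=T+\lambda s,\qquad x=\lambda^{3/2}\cX/\sqrt\kappa,\qquad Y=Y_0+\frac{\sqrt\lambda}{2\sqrt b}B .$$
Then $R/\lambda\to B^2/4-s$ as $\lambda\to0$. By \eqref{final}, locally uniformly in $B$,
$$\sqrt{\kappa/\lambda}\;u\to-A(s,\cX,B),\qquad\frac G{\gamma_*\lambda}\to3A^2+\frac{B^2}4-s .$$
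For $|B|\geq B_0$ with $B_0$ large, and $Y\leq Y_0+1$, we have $G\gtrsim R\gtrsim\lambda B^2$. These labels occupy a height $O(\lambda^{-1/2}/B_0)$, and on them $|u|\lesssim x/R\lesssim\sqrt\lambda/B_0^2$. For $Y\geq Y_0+1$ we have $|u|\lesssim\lambda^{3/2}$. Thus $\sqrt\lambda\,y/\mu$ converges to the integral in \eqref{Theta}. Since $A\to0$ as $|B|\to\infty$, the function $\Theta$ is continuous, and (i) follows.

\smallskip
\noindent\textbf{Step 3} \emph{The jet.} For $t>T$ close to $T$, the function $R(t,\cdot)$ has exactly two zeros $Y_-<Y_+$, and they are simple. On bounded sets of labels,
$$|u^E-u|/G\lesssim X/\rho\leq|R|^{-1/2},$$
which is integrable. Let $x\downarrow0$. Where $R>0$ the integrand tends to $0$. Where $R<0$, $X$ tends to the positive zero $X_*$ of $\bar x$, and $U$ has a limit by \eqref{sup} with $j=1$. So $q(t)$ exists, by dominated convergence.

As $t\downarrow T$ we have $X_*^2\sim|R|/\kappa$ and $\bar x_X(X_*)\sim2\kappa X_*^2$. Also $|R|\sim b(Y-Y_-)(Y_+-Y)$, uniformly on $(Y_-,Y_+)$. Therefore
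$$q(t)\sim\int_{Y_-}^{Y_+}\frac{dY}{2\gamma_*\sqrt{\kappa|R|}}\longrightarrow\frac\pi{2\gamma_*\sqrt{\kappa b}}=\frac{\pi\mu}{\sqrt\kappa}.$$

\smallskip
\noindent\textbf{Step 4} \emph{The exponent $7/4$.} This step only uses formal series. Fix $Y_1>Y_0$, and write the height of this label as
$$\Delta(t,x)=\int_0^{Y_1}\frac{X_x}\gamma\,dY=\sum_{n\geq0}\Delta_n(t)x^{2n}.$$
Inverting \eqref{series}, we find that the coefficient of $x^{2n}$ in $X_x/\gamma$ is $O(R^{-3n-1})$. For $n=1$ it equals $-3K/(\gamma_0R^4)+O(R^{-3})$. By Step 1,
$$\Delta_n=O(\tau^{-3n-1/2}),\qquad\Delta_1\sim-c\kappa\,\tau^{-7/2}.$$

Above $Y_1$ we have $u=\sum_j\tilde u_j(t,y-\Delta(t,x))\,x^{2j+1}$. The functions $\tilde u_j(t,z)$ are smooth up to time $T$ for $z\geq0$, because $R\geq c$ there. Consider the coefficient of $x^{2i+1}$ in $u$ at the height $y=\Delta_0+z$. It is a finite linear combination of terms
$$\pa_z^l\tilde u_j(t,z)\,\Delta_{n_1}\cdots\Delta_{n_l},\qquad j+n_1+\dots+n_l=i,\quad n_1,\dots,n_l\geq1 .$$
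Such a term is $O(\tau^{-3(i-j)-l/2})$. So the coefficient equals
$$\frac{(-\Delta_1)^i}{i!}\,\pa_z^i\tilde u_0(t,z)+O\big(\tau^{-\frac72i+\frac12}\big).$$
The function $\tilde u_0(T,\cdot)=\alpha-1/R(T,\cdot)$ is bounded on $[0,\infty)$. It is not constant if $Y_1$ is close to $Y_0$. So it is not a polynomial, and $\pa_z^i\tilde u_0(T,z)\neq0$ for some $z$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sign}]
Take $\chi\in C_c^\infty(0,\infty)$ with $\chi(Y_0)=1$. Solve the homogeneous version of \eqref{Hn} for $n=1$ on $[t_0,T]$, with homogeneous wall conditions and datum $(R_1,\gamma_1)=(\chi,0)$. The bounds in the proof of Proposition \ref{pr:axis} are uniform in $t_0\in[T/2,T)$. So $R_1(T,Y_0)\geq1/2$ if $t_0$ is close to $T$.

By Lemmas \ref{lem:hodo} and \ref{lem:euler}, this solution corresponds to a solution $\zeta'$ of the linear equation for $\zeta$, which is homogeneous since $u^E=0$. The function $\zeta'(t_0,\cdot)$ is Schwartz and vanishes near the wall. At $y^*(t)$ we have $\zeta'=R_1/R^4$, so $\tau^4\zeta'(t,y^*(t))\to R_1(T,Y_0)$. We take $\zeta_0=\zeta'(t_0,\cdot)/R_1(T,Y_0)$ and use the formula for $\kappa$ in Theorem \ref{th:2}. Assumption (H2) holds because $\xi=\xi_{yy}=0$ at the wall.
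\end{proof}

\appendix
\section{Functional analysis}

\begin{lemma}\label{lem:A}
Let $\mathcal O\subset\mathbb C$ be open and convex. Assume that it contains the disc of centre $x_*$ and radius $c$, and lies in the disc of centre $x_*$ and radius $1$. Let $\mathsf d(x)$ be the distance to $\pa\mathcal O$. If $f$ is holomorphic on $\mathcal O$ with values in a Hilbert space, then
$$\sup_{\mathcal O}\|f\|^2\leq C(c)\sum_{j\leq2}\int_{\mathcal O}\mathsf d\,\|\pa_x^jf\|^2\,dx_1dx_2 .$$
\end{lemma}

\begin{proof}
Normalise the sum on the right to $1$. The mean value property on the disc of centre $x$ and radius $\mathsf d(x)/2$ gives $\|\pa_x^jf(x)\|\leq C\mathsf d(x)^{-3/2}$ for $j\leq2$. By convexity, $\mathsf d(x_*+s(x-x_*))\geq c(1-s)$ for $0\leq s\leq1$. Taylor's formula at $x_*$ then bounds $\|f(x)\|$ by $C(c)\big(1+\int_0^1(1-s)^{-1/2}ds\big)$.
\end{proof}

\begin{thebibliography}{99}
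\bibitem{BZ} W. H. H. Banks, M. B. Zaturska, \emph{The collision of unsteady laminar boundary layers}, J. Engrg. Math. 13 (1979), 193--212.
\bibitem{BB} C. Bardos, S. Benachour, \emph{Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\mathbb R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 4 (1977), 647--687.
\bibitem{CO} X. Chen, H. Okamoto, \emph{Global existence of solutions to the Proudman--Johnson equation}, Proc. Japan Acad. Ser. A 76 (2000), 149--152.
\bibitem{CGIM} C. Collot, T.-E. Ghoul, S. Ibrahim, N. Masmoudi, \emph{On singularity formation for the two-dimensional unsteady Prandtl system around the axis}, J. Eur. Math. Soc. 24 (2022), 3703--3800; arXiv:1808.05967.
\bibitem{CGM} C. Collot, T.-E. Ghoul, N. Masmoudi, \emph{Singularities and unsteady separation for the inviscid two-dimensional Prandtl system}, Arch. Ration. Mech. Anal. 240 (2021), 1349--1430.
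\bibitem{CIQ} C. Collot, S. Ibrahim, L. Qian, \emph{Near-blowup asymptotic analysis and analytical extension for the inviscid primitive equations}, arXiv:2610.28403.
\bibitem{Co} P. Constantin, \emph{An Eulerian--Lagrangian approach to the Navier--Stokes equations}, Comm. Math. Phys. 216 (2001), 663--686.
\bibitem{DM} A.-L. Dalibard, N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. IH\'ES 130 (2019), 187--297.
\bibitem{DG} H. Dietert, D. G\'erard-Varet, \emph{Well-posedness of the Prandtl equations without any structural assumption}, Ann. PDE 5 (2019), Art. 8.
\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer, Y. Maekawa, \emph{Boundary-layer separation beyond the square-root law}, arXiv:2610.01689.
\bibitem{EE} W. E, B. Engquist, \emph{Blowup of solutions of the unsteady Prandtl's equation}, Comm. Pure Appl. Math. 50 (1997), 1287--1293.
\bibitem{Ga} P. R. Garabedian, \emph{Partial Differential Equations}, Wiley, 1964.
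\bibitem{GVD} D. G\'erard-Varet, E. Dormy, \emph{On the ill-posedness of the Prandtl equation}, J. Amer. Math. Soc. 23 (2010), 591--609.
\bibitem{IM} S. Iyer, N. Masmoudi, \emph{Reversal in the stationary Prandtl equations}, arXiv:2203.02845.
\bibitem{KV} I. Kukavica, V. Vicol, \emph{On the local existence of analytic solutions to the Prandtl boundary layer equations}, Commun. Math. Sci. 11 (2013), 269--292.
\bibitem{KVW} I. Kukavica, V. Vicol, F. Wang, \emph{The van Dommelen and Shen singularity in the Prandtl equations}, Adv. Math. 307 (2017), 288--311.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{SC} M. Sammartino, R. E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. I}, Comm. Math. Phys. 192 (1998), 433--461.
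\bibitem{VD} L. L. Van Dommelen, \emph{On the Lagrangian description of unsteady boundary-layer separation. Part 2. The spinning sphere}, J. Fluid Mech. 210 (1990), 627--645.
\bibitem{VC} L. L. Van Dommelen, S. J. Cowley, \emph{On the Lagrangian description of unsteady boundary-layer separation. Part 1. General theory}, J. Fluid Mech. 210 (1990), 593--626.
\bibitem{VDS} L. L. Van Dommelen, S. F. Shen, \emph{The spontaneous generation of the singularity in a separating laminar boundary layer}, J. Comput. Phys. 38 (1980), 125--140.
\end{thebibliography}

\end{document}
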